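\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\ph}{\varphi}

\begin{document}

\title{The Phonon Gap of Lattice Bose Gases\\ in the Thermodynamic Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N=\rho L^3$ bosons on a three-dimensional periodic lattice of side $L$, with a weak on-site repulsion $U$. We prove that the first excitation energy is bounded above and below by constant multiples of the phonon energy $\sqrt{U\rho}/L$ of Bogoliubov theory. The bounds hold in the thermodynamic limit, with $U$ and $\rho$ fixed, and the constants are uniform down to zero density.
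\end{abstract}

\section{Introduction and main result}

Let $\Lambda=(\mathbb Z/L\mathbb Z)^3$ and $V=L^3$. We study $N=\rho V$ bosons on $\Lambda$, with the Bose--Hubbard Hamiltonian
\begin{equation}\label{eq:H}
H_N=\sum_{i=1}^N-\Delta_{x_i}+U\sum_{1\le i<j\le N}\one_{x_i=x_j}
\end{equation}
acting on the space $\ell^2_s(\Lambda^N)$ of symmetric functions. Here $U>0$ and $-\Delta F(x)=\sum_{x'\sim x}(F(x)-F(x'))$. We write $E_N$ for the ground state energy, which is simple, and $\gamma_N$ for the smallest positive eigenvalue of $H_N-E_N$.

According to Bogoliubov \cite{B}, the excitations of the gas are built from quasi-particles with energy
\[
\epsilon(p)=\sqrt{\hat p^4+2U\rho\,\hat p^2},\qquad \hat p^2=\sum_{j=1}^34\sin^2(p_j/2).
\]
On scales larger than the healing length $\xi=(U\rho)^{-1/2}$, these are sound waves. The interaction should therefore raise the gap from its free value, of order $L^{-2}$, to the order $\sqrt{U\rho}/L$.

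In the continuum, Bogoliubov's spectrum has been derived in the mean-field limit \cite{S}, also in slowly growing boxes \cite{DN}, and in the Gross--Pitaevskii limit \cite{BBCS}. Brennecke, Caporaletti and Schlein \cite{BCS} went further along the scalings $L=N^{1-\kappa}$, which lead from the Gross--Pitaevskii limit at $\kappa=0$ to the thermodynamic limit at $\kappa=2/3$. They treated very small $\kappa>0$, and Brooks \cite{Br} reached $\kappa<1/8$. In the thermodynamic limit, the theory has been tested through the energy and the free energy per unit volume; see for example \cite{FS,FJ}. Condensation in this limit was proved for hard-core lattice bosons at half filling in \cite{KLS} and, very recently, for dilute continuum gases in the preprints \cite{O1,O2}. These results do not resolve individual eigenvalues, whose distance from $E_N$ is of order $1/L$ while $E_N$ is of order $L^3$. The problem of the excitation spectrum at fixed density and fixed coupling is raised in \cite{CDZ,DN,BCS}.

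We prove that, for \eqref{eq:H}, the spectrum starts at the phonon scale in arbitrarily large boxes.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$ there are $U_0,C>0$ with the following property. If
\begin{equation}\label{eq:hyp}
0<U\le U_0,\qquad U\rho\le1,\qquad L\ge C\xi^{1+\eps},
\end{equation}
then
\begin{equation}\label{eq:main}
\frac1C\,\frac{\sqrt{U\rho}}{L}\le\gamma_N\le C\,\frac{\sqrt{U\rho}}{L}.
\end{equation}
Moreover, for every total momentum $p\neq0$, the lowest eigenvalue $\gamma_N(p)$ of $H_N-E_N$ in the sector of momentum $p$ satisfies $\gamma_N(p)\le C\epsilon(p)$.
\end{theorem}

{\it Remark:} Taking $\eps=1$, we obtain absolute constants $U_0,C$ such that, for all fixed $U\le U_0$ and $0<\rho<1/U$,
\[
C^{-1}\sqrt{U\rho}\le\liminf L\gamma_N\le\limsup L\gamma_N\le C\sqrt{U\rho}
\]
as $L\to\infty$ with $N/L^3\to\rho$. The lower bound is the main point. It concerns every excited state, whatever its momentum. We know of no earlier bound of this order for an interacting three-dimensional Bose gas in the thermodynamic limit.

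\medskip

{\it Remark:} For $L=N^{1-\kappa}$ with any $\kappa\in(0,2/3]$ and a fixed, sufficiently small $U$, condition \eqref{eq:hyp} holds for large $N$ with $\eps=\kappa/2$. After rescaling to the unit torus, the gap $L^2\gamma_N$ is of order $N^{\kappa/2}$. This is the order found in \cite{BCS,Br} for small $\kappa$.

\medskip

{\it Remark:} For $|p|\le R/L$, the theorem shows that $\gamma_N(p)$ is comparable with $\sqrt{U\rho}\,|p|$, with constants depending on $R$. We do not prove a linear lower bound at larger momenta, and we do not identify the limit of $L\gamma_N$. The proof uses that the interaction is on-site, so it does not apply as it stands to continuum gases.

\medskip

The proof does not compare $H_N$ with a quadratic Hamiltonian. Instead, we freeze all but two particles in the $(N+1)$-particle ground state $\Theta$. For each frozen configuration $\om$, the matrix $A_\om=(\Theta(x,y,\om))_{x,y}$ is invertible and has exactly one positive eigenvalue. To an $N$-particle function $\Phi$ we associate the $(N-1)$-particle function
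\[
B(\Phi)(\om)=\Phi(\cdot,\om)\cdot A_\om^{-1}\Phi(\cdot,\om).
\]
In Section \ref{sec:bochner} we show that $B(\Phi)$ obeys a pointwise inequality of Bochner type, with a coercive term proportional to $U$ and no error terms. If $\Phi$ has excitation energy $\gamma$, this inequality bounds $A_\om^{-1}\Phi(\cdot,\om)$ by $(\gamma/U)^{1/2}$, in suitable units. A one-particle Poincar\'e inequality bounds the variation of $\Phi(\cdot,\om)$ relative to the ground state by $L(\gamma/\rho)^{1/2}$. The product of the two cannot be small, and this gives \eqref{eq:main}.

The Poincar\'e inequality carries weights given by the ground states. We control them in Sections \ref{sec:apriori} and \ref{sec:regular}, for most configurations in any non-negative state of low energy. Section \ref{sec:proof} completes the proof, and Appendix \ref{sec:app} contains some energy estimates.

The signature condition is the one that defines Lorentzian polynomials \cite{BH}, and it is closely related to the Lee--Yang property \cite{SF}. The latter was recently used to bound gaps induced by an external field \cite{RT,BGLW}; see also \cite{We} for stability-preserving semigroups. We make no claim of novelty for the signature property or for the convexity of $E_N$ in $N$, although we prove both. The use of an inverse Hessian is modeled on Brascamp--Lieb \cite{BL} and Bakry--\'Emery \cite{BE}.

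\section{Ground States and the Bochner Inequality}\label{sec:bochner}

We assume $L\ge3$ and write $\E$ for averages over lattice variables. The scalar product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|=\|\cdot\|_2$ and $\|\cdot\|_s$ refer to this normalized measure, whereas $u\cdot b=\sum_{x\in\Lambda}u(x)b(x)$. Functions are real, except in Section \ref{sec:upper}.

We let $H_n$ act on all of $\ell^2(\Lambda^n)$. Its off-diagonal entries equal $-1$ between neighboring configurations $\eta\sim\eta'$, which differ by one step of one particle, and vanish otherwise. By the Perron--Frobenius theorem, its ground state $\Psi_n$ is unique, positive and symmetric. Thus $K=H_n-E_n\ge0$, also on non-symmetric functions. We set $E_0=0$ and $\cE(X)=\langle X,KX\rangle$. In sums over neighbors, a prime on a function means that it is evaluated at the neighbor. For all $Y$ and $g$,
\begin{equation}\label{eq:gsr}
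\cE(gY)=\cD_Y(g)+\langle g^2Y,KY\rangle,\qquad
\cD_Y(g)=\tfrac12\,\E_\eta\sum_{\eta'\sim\eta}YY'(g-g')^2 .
\end{equation}

In this section $N\ge1$ and $U>0$ are arbitrary. We put $\Psi=\Psi_N$, $\Theta=\Psi_{N+1}$ and $A_\om(x,y)=\Theta(x,y,\om)$ for $\om\in\Lambda^{N-1}$. Let $\cN_x(\om)$ be the number of particles of $\om$ at $x$, and let $h_\om=-\Delta+U\cN_{\cdot}(\om)$. The equation for $\Theta$ reads
\begin{equation}\label{eq:A}
E_{N+1}A_\om=h_\om A_\om+A_\om h_\om+U\operatorname{diag}A_\om+(H_{N-1}A)_\om ,
\end{equation}
where $H_{N-1}$ acts on $\om$. We will use the following fact from linear algebra. If a symmetric matrix $A$ has at most one positive eigenvalue and $A(z,z)>0$, then
\begin{equation}\label{eq:space}
(Au)(z)=0\quad\Longrightarrow\quad u\cdot Au\le0 .
\end{equation}

\begin{lemma}\label{lem:sign}
Each $A_\om$ is invertible and has exactly one positive eigenvalue. For all $b\in\mathbb R^\Lambda$ and $x,y\in\Lambda$,
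\begin{equation}\label{eq:star}
A_\om(x,y)\;b\cdot A_\om^{-1}b\le2\,b(x)b(y).
\end{equation}
\end{lemma}

\begin{proof}
Fix $N$ and $L$. Let $\Gamma$ be the solution of $-\Delta\Gamma=\one_{\{0\}}-1/V$ with mean zero. As $U\to0$, we have $\Theta=1-\frac U2\sum_{i<j}\Gamma(x_i-x_j)+O(U^2)$. Hence, for small $U$, each $A_\om$ is negative definite on vectors of mean zero and has the stated signature.

Suppose that there is a smallest $U>0$ for which $A_\om u=0$ for some $\om$ and $u\ne0$. At this $U$, all $A_{\om'}$ have at most one positive eigenvalue. If $\om'$ arises from $\om$ by moving a particle from $z$ to $z'$, the symmetry of $\Theta$ gives $(A_{\om'}u)(z)=(A_\om u)(z')=0$. So $u\cdot A_{\om'}u\le0$, and \eqref{eq:A} yields the contradiction
\[
0=U\sum_xu(x)^2A_\om(x,x)-\sum_{\om'\sim\om}u\cdot A_{\om'}u>0 .
\]

To prove \eqref{eq:star}, write $A=A_\om$ and let $x\neq y$. On the plane of the coordinates $x,y$, the form $A$ has signature $(1,1)$. On the $A$-orthogonal complement of this plane it is negative. Therefore
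\[
b\cdot A^{-1}b\le\frac{2A(x,y)b(x)b(y)-A(y,y)b(x)^2-A(x,x)b(y)^2}{A(x,y)^2-A(x,x)A(y,y)} .
\]
If $b(x)b(y)<0$, the claim follows at once. Otherwise, bound the numerator by $2b(x)b(y)[A(x,y)-\sqrt{A(x,x)A(y,y)}]$. For $x=y$, the same reasoning gives $b\cdot A^{-1}b\le b(x)^2/A(x,x)$.
\end{proof}

For $\Phi,\widetilde\Phi\in\ell^2_s(\Lambda^N)$, let $u^\Phi_\om=A_\om^{-1}\Phi(\cdot,\om)$. We define symmetric functions of $\om$ by
\[
B(\Phi,\widetilde\Phi)=u_\om^\Phi\cdot\widetilde\Phi(\cdot,\om),\qquad B(\Phi)=B(\Phi,\Phi),\qquad D(\Phi)=U\sum_xu^\Phi_\om(x)^2A_\om(x,x).
\]

\begin{prop}\label{prop:bochner}
Let $\alpha=E_{N+1}+E_{N-1}-2E_N$. For every $\Phi\in\ell^2_s(\Lambda^N)$ we have, pointwise,
\begin{equation}\label{eq:bochner}
(K+\alpha)B(\Phi)\ge2B(\Phi,K\Phi)+D(\Phi).
\end{equation}
Moreover, $0<\alpha<2\gamma_N$ and $B(\Psi)>0$ everywhere. If $\Phi$ is an excited eigenfunction of $H_N$, then $B(\Phi)$ is negative somewhere.
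\end{prop}

\begin{proof}
Fix $\om$ and write $u_\om=u_\om^\Phi$. Consider
\[
F(\om')=2u_\om\cdot\Phi(\cdot,\om')-u_\om\cdot A_{\om'}u_\om
=B(\Phi)(\om')-(u_\om-u_{\om'})\cdot A_{\om'}(u_\om-u_{\om'}).
\]
If $\om'$ arises by moving a particle from $z$ to $z'$, then
\[
\big(A_{\om'}(u_\om-u_{\om'})\big)(z)=\Phi(z',\om)-\Phi(z,\om')=0 .
\]
By \eqref{eq:space}, $F\ge B(\Phi)$ at all neighbors of $\om$, with equality at $\om$. Hence $H_{N-1}F\le H_{N-1}B(\Phi)$ at $\om$.

Now $(H_N\Phi)(\cdot,\om)=h_\om\Phi(\cdot,\om)+(H_{N-1}\Phi)(\cdot,\om)$. We multiply this by $2u_\om$ and subtract \eqref{eq:A}, tested on both sides with $u_\om$. The terms with $h_\om$ cancel, and at $\om$ we obtain
\[
2B(\Phi,H_N\Phi)-E_{N+1}B(\Phi)=H_{N-1}F-D(\Phi).
\]
This proves \eqref{eq:bochner}.

If $K\Phi=\gamma\Phi$ and $\Phi\neq0$, pairing \eqref{eq:bochner} with $\Psi_{N-1}$ gives
\begin{equation}\label{eq:pair}
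(\alpha-2\gamma)\langle\Psi_{N-1},B(\Phi)\rangle\ge\langle\Psi_{N-1},D(\Phi)\rangle>0 .
\end{equation}
Thus $\alpha$ never equals $0$ or $2\gamma_N$. For small $U$ we have $\alpha=U/V+O(U^2)\in(0,2\gamma_N)$. By continuity, $0<\alpha<2\gamma_N$ for all $U>0$. Since $(K+\alpha)^{-1}$ has a positive kernel, $B(\Psi)>0$. The last claim follows from \eqref{eq:pair}.
\end{proof}

In particular, $E_n$ is convex in $n$.

\section{A-Priori Bounds on Low-Energy States}\label{sec:apriori}

From now on we assume \eqref{eq:hyp}, with $U_0$ small and $C$ large. We set
\[
\mu=U\rho=\xi^{-2},\qquad s=12/\eps,\qquad\beta=3s/2 .
\]
Constants $c,C>0$ depend only on $\eps$, unless stated otherwise. Note that $N\ge\rho\xi^3\ge1/U$ is large. Particle numbers $n$ will satisfy $|n-N|\le3$, so that $n/V$ is comparable with $\rho$.

For functions $\psi>0$ and $F$ on $\Lambda$, let $d_\psi(F)=\sum\psi\psi'(F-F')^2$, summed over the edges of $\Lambda$. For symmetric $Y>0$ and $g$ on $\Lambda^n$,
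\begin{equation}\label{eq:slice}
\cD_Y(g)=\frac nV\,\E_\om\,d_{Y(\cdot,\om)}\big(g(\cdot,\om)\big).
\end{equation}
Put $k(z)=\sum_{z'\sim z}(\Gamma(z)-\Gamma(z'))^2$. In three dimensions, $\sum_zk(z)=2\Gamma(0)\le C$. Summation by parts against $\Gamma(\cdot-x)-\Gamma(\cdot-y)$ and Cauchy--Schwarz give
\begin{equation}\label{eq:res}
|F(x)-F(y)|^2\le d_\psi(F)\sum_z\frac{k(z-x)+k(z-y)}{\psi(z)^2}.
\end{equation}
The discrete Sobolev inequality and H\"older's inequality give
\begin{equation}\label{eq:sob}
\|F-\E F\|_3\le CL\|\nabla F\|_{3/2}\le CLV^{-1/2}\|1/\psi\|_6\,d_\psi(F)^{1/2}.
\end{equation}
Finally, with $|w|$ the graph distance to the origin, the kernel of $e^{t\Delta}$ obeys the standard bound
\begin{equation}\label{eq:heat}
\pi_t(w)\le Ct^{-3/2}e^{-|w|/\xi}\qquad(0<t\le\xi^2).
\end{equation}

The next lemma is proved in Appendix \ref{sec:app}. We denote by $a_0^*,a_0$ the creation and annihilation operators of the constant orbital.

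\begin{lemma}\label{lem:energy}
The following bounds hold.
\begin{enumerate}[i)]
\item $c\mu\le E_{n+1}-E_n\le2\mu$.
\item $\cN_z\le C(\rho+K)$ on $\ell^2(\Lambda^n)$, for every $z\in\Lambda$.
\item $\cE(a_0^*X)+\cE(a_0X)\le CN\big(\cE(X)+UV^{-1}\|X\|^2\big)$ for all $X\in\ell^2_s(\Lambda^n)$.
\end{enumerate}
\end{lemma}

Our main a-priori bound controls high moments of the factor by which a positive approximate ground state changes when one particle is relocated.

\begin{prop}\label{prop:mom}
There is a constant $\sigma>0$ such that every $Z\in\ell^2_s(\Lambda^{n+1})$ with $Z>0$ and $|KZ|\le\sigma\mu Z$ satisfies
\begin{equation}\label{eq:mom}
\E_{x,y,\eta}\frac{Z(x,\eta)^{2+2\beta}}{Z(y,\eta)^{2\beta}}
+\E_{x,y,\om}\frac{Z(x,y,\om)^{2+2\beta}}{Z(y,y,\om)^{2\beta}}\le C\|Z\|^2 .
\end{equation}
Here $\eta\in\Lambda^n$ and $\om\in\Lambda^{n-1}$.
\end{prop}

\begin{proof}
Let $\|Z\|=1$ and $\nu=E_{n+1}-E_n$. We set
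\[
G(x,y;\eta)=Z(x,\eta)^{1+\beta}Z(y,\eta)^{-\beta},\qquad\cL=-\Delta_x-\Delta_y+K_\eta .
\]
By assumption, $|(\cL+U\cN_x-\nu)Z(x,\eta)|\le\sigma\mu Z(x,\eta)$, and the same holds with $y$ in place of $x$. The function $(a,b)\mapsto a^{1+\beta}b^{-\beta}$ is convex and homogeneous of degree one, so it lies above its tangent planes, which pass through the origin. Since $\cL$ has non-positive off-diagonal entries,
\begin{equation}\label{eq:sub}
\cL G\le\big[\nu+\beta U\cN_y-(1+\beta)U\cN_x+(1+2\beta)\sigma\mu\big]G .
\end{equation}

{\it Step 1: energy and density.} Let $\ell=\sigma^{-1/2}\xi$, and let $\chi(w)^2$ be the multiple of $e^{-|w|/\ell}$ with $\E\chi^2=1$. For $w\in\Lambda$ we define
\[
G_w=\chi(y-x-w)G,\qquad m_w=\|G_w\|^2,\qquad\fm=\max_wm_w,
\]
and we write $\langle O\rangle_w=\langle G_w,OG_w\rangle$. From \eqref{eq:sub} and the identity \eqref{eq:gsr} for $\cL$,
\begin{equation}\label{eq:Gw}
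\langle\cL\rangle_w\le(\nu+C\sigma\mu)m_w+\beta U\langle\cN_y\rangle_w-(1+\beta)U\langle\cN_x\rangle_w .
\end{equation}
We apply Lemma \ref{lem:energy} ii) at fixed $x,y$. Since $U$ is small, we get
\begin{equation}\label{eq:up}
\langle\cL\rangle_w\le C\mu m_w,\qquad\langle\cN_z\rangle_w\le C\rho m_w ,
\end{equation}
where the site $z$ may be any function of $x$ and $y$.

On the other hand,
\[
\cL+U\cN_x+U\cN_y+U\one_{x=y}=H_{n+2}-E_n\ge2\nu ,
\]
and $\one_{x=y}\le2/V+C(-\Delta_y)$ by \eqref{eq:res}. Combining this with \eqref{eq:Gw} and \eqref{eq:up}, we find
\[
\nu m_w\le(1+\beta)U\langle\cN_y\rangle_w+C(\sigma+U)\mu m_w .
\]
The constants so far are independent of $\sigma\le1$. We fix $\sigma$ small, and we may assume $\ell\le L$. Since $\nu\ge c\mu$,
\begin{equation}\label{eq:low}
\E\,G_w(x,y;y,\om)^2=\frac Vn\langle\cN_y\rangle_w\ge c\,m_w .
\end{equation}

{\it Step 2: fixed distance between the two marked points.} We claim that, for all $w,w'\in\Lambda$,
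\begin{equation}\label{eq:fixed}
\E\,\chi(y-x-w)^2\,\cN_y(\eta)\,G(x,x+w';\eta)^2\le C\rho\,\fm .
\end{equation}
For $z\in\Lambda$ let $h(\eta)^2=\E_{z'}\chi(z'-z)^2\cN_{z'}(\eta)$ and $J_z(x,y)=\E_\eta\,h^2G^2$. Multiply \eqref{eq:sub} by $h^2G$ and average over $\eta$. We use \eqref{eq:gsr}, the inequality $G(G-G')\ge(G^2-G'^2)/2$ and the bound $\sum_{\eta'\sim\eta}(h-h')^2\le C\ell^{-2}h^2$. This gives
\[
\tfrac12(-\Delta_x-\Delta_y)J_z+\cE\big(hG(x,y;\cdot)\big)\le C\mu J_z+\beta U\,\E_\eta\,\cN_yh^2G^2 .
\]
By Lemma \ref{lem:energy} ii), it follows that $(-\Delta_x-\Delta_y)J_z\le C\mu J_z$. Hence $J_z\le Ce^{\xi^2(\Delta_x+\Delta_y)}J_z$. The left side of \eqref{eq:fixed} equals $\E_xJ_{x+w}(x,x+w')$, and is therefore at most
\[
C\sum_{w''}\pi_{\xi^2}(w'')\,\E_x\sum_y\pi_{\xi^2}(y-x+w''-w')\,J_{x-w''+w}(x,y).
\]
Since $\pi_{\xi^2}\le C\chi^2/V$ by \eqref{eq:heat}, the claim follows from \eqref{eq:up}.

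{\it Step 3: moving a particle from $y$ to $x$.} Choose $w$ with $m_w=\fm$. For fixed $x,y,\om$ set
\[
\psi(z)=Z(y,z,\om),\qquad F(z)=\frac{G_w(x,y;z,\om)}{\psi(z)},\qquad
R=\sum_z\big(k(z-x)+k(z-y)\big)\frac{\psi(y)^2}{\psi(z)^2}.
\]
In the $n+1$ variables $(y,\eta)$ we have $H_{n+1}-E_{n+1}\le\cL+U\cN_y$. We apply \eqref{eq:gsr} in these variables, with $Y=Z$ and $gY=G_w$, and keep only the jumps of $\eta$. By \eqref{eq:slice} and \eqref{eq:up}, we obtain $\E\,d_\psi(F)\le CU\fm$. Inequality \eqref{eq:res} gives
\begin{equation}\label{eq:move}
G_w(x,y;y,\om)\le\frac{\psi(y)}{\psi(x)}\,G_w(x,y;x,\om)+\big(R\,d_\psi(F)\big)^{1/2}.
\end{equation}
By the symmetry of $Z$, we have $G(x,z;y,\om)=\psi(x)^{1+\beta}\psi(z)^{-\beta}$. Jensen's inequality thus yields
\begin{align*}
&\E\,G_w(x,y;y,\om)^2R^\beta\\
&\quad\le\frac C\rho\sum_{w'}k(w')\,\E\,\chi(y-x-w)^2\cN_y(\eta)\big[G(x,y+w';\eta)^2+G(x,x+w';\eta)^2\big]\le C\fm ,
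\end{align*}
where we used \eqref{eq:up} for the first term and \eqref{eq:fixed} for the second.

For $M\ge1$ we split the left side of \eqref{eq:low} into three parts. The part where $R>M$ is at most $CM^{-\beta}\fm$. The part where $R\le M$ and $\psi(x)>M\psi(y)$ is at most $C(M^{-2}+MU)\fm$, by \eqref{eq:move} and \eqref{eq:up}. The rest is at most
\[
M^{2\beta}\,\frac Vn\,\E\,\chi(y-x-w)^2\cN_y(\eta)Z(x,\eta)^2\le CM^{2\beta},
\]
by Lemma \ref{lem:energy} ii) and $\E_x\cE(Z(x,\cdot))\le\nu+\sigma\mu$. Choosing $M$ large and then $U_0$ small, we conclude that $\fm\le C$. Averaging $m_w$ and $(V/n)\langle\cN_y\rangle_w$ over $w$ gives \eqref{eq:mom}.
\end{proof}

To pass from the pointwise hypothesis on $KZ$ to a hypothesis on the energy, we use a penalization in the spirit of Ekeland's principle \cite{E}.

\begin{lemma}\label{lem:eke}
Let $X\in\ell^2_s(\Lambda^n)$ be normalized, with $0\le X\le M\Psi_n$ for some $M>0$ and $\cE(X)<\sigma\mu$. Then there is a symmetric $Z$ such that
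\[
0<Z\le M\Psi_n,\qquad|KZ|\le\sigma\mu Z,\qquad\cE(Z)+\sigma\mu\,\E|Z^2-X^2|\le\cE(X).
\]
\end{lemma}

\begin{proof}
Minimize the left side of the last inequality over symmetric $Z$ with $0\le Z\le M\Psi_n$. Comparison with $X$ proves that inequality and shows that $Z\neq0$. Where $Z<M\Psi_n$, increasing $Z$ on one permutation orbit gives $KZ\ge-\sigma\mu Z$. Where $Z=M\Psi_n$, we have $KZ\ge MK\Psi_n=0$. It follows that all neighbors of a zero of $Z$ are zeros, so $Z>0$. Decreasing $Z$ now gives $KZ\le\sigma\mu Z$.
\end{proof}

For each $w\in\Lambda$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
\|Z\|^{2+4\beta}\le\Big(\E\,Z(x,\eta)Z(x+w,\eta)\Big)^{2\beta}\,\E\frac{Z(x,\eta)^{2+2\beta}}{Z(x+w,\eta)^{2\beta}}.
\end{equation}
Hence $\|a_0Z\|^2\ge cN\|Z\|^2$ in Proposition \ref{prop:mom}. In Lemma \ref{lem:eke} we have $\|X-Z\|^2\le\cE(X)/(\sigma\mu)$. So there is $c>0$ such that, for normalized symmetric $X\ge0$,
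\begin{equation}\label{eq:bec}
\cE(X)\le c\mu\quad\Longrightarrow\quad\langle X,a_0^*a_0X\rangle\ge cN .
\end{equation}

\section{Regular Configurations}\label{sec:regular}

Let $M\ge1$ and $\fe>0$. We call $\om\in\Lambda^{N-1}$ {\it $(M,\fe)$-regular} if there are a positive multiple $\psi$ of $\Psi(\cdot,\om)$, a positive multiple $A$ of $A_\om$ and a vector $w\in\mathbb R^\Lambda$ such that
\begin{gather}
\|\psi\|_{12}+\|1/\psi\|_6+\|1/A(x,x)\|_6\le M,\label{eq:R1}\\
w\cdot\psi\ge1/M,\qquad\|\psi-Aw\|_*^2\le ML^2\fe/\rho .\label{eq:R2}
\end{gather}
Here $\|b\|_*^2=\sum_xb(x)^2/A(x,x)$. By \eqref{eq:sob} and H\"older's inequality, for all $h$, $F$ and $\ph>0$,
\begin{equation}\label{eq:poinc}
\|h(F-\E F)\|_*\le CL\,\|h\|_{12}\,\|1/A(x,x)\|_6^{1/2}\,\|1/\ph\|_6\;d_\ph(F)^{1/2}.
\end{equation}

We also fix a dyadic partition of unity $(\chi_j)_{j\in\mathbb Z}$ on $(0,\infty)$, with $\chi_j\ge0$ supported in $[2^j,2^{j+2}]$ and
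\begin{equation}\label{eq:part}
\sum_j\chi_j^2=1,\qquad\sum_j\big(\chi_j(t)-\chi_j(t')\big)^2\le C\frac{(t-t')^2}{(t+t')^2}.
\end{equation}
We set $\chi_j(0)=0$.

\begin{prop}\label{prop:reg}
For every $\delta>0$ there are $M,\theta_0>0$, depending only on $\delta$ and $\eps$, with the following property. Suppose that $U/V\le\fe\le\theta_0/(\xi L)$, and let $Z_0\in\ell_s^2(\Lambda^{N+1})$ satisfy $Z_0\ge0$ and $\cE(Z_0)\le\fe\|Z_0\|^2$. Then
\[
\E\,Z_0(x,y,\om)^2\,\one\{\om\text{ is not $(M,\fe)$-regular}\}\le\delta\|Z_0\|^2 .
\]
\end{prop}

\begin{proof}
In this proof, constants may depend on $\delta$.

{\it Step 1: reduction to a good set of $\om$.} By \eqref{eq:gsr} and \eqref{eq:part}, the energies of the pieces $\chi_j(Z_0/\Theta)Z_0$ add up to at most $C\cE(Z_0)$. Their squares add up to $Z_0^2$. Discarding pieces of total mass at most $\delta\|Z_0\|^2/2$, it suffices to prove the claim, with $\delta/2$, for a normalized piece $Z_1$ with $\cE(Z_1)\le C\fe$. After multiplying $\Theta$ by a constant, we have $\Theta/4\le Z_1\le\Theta$ on the support of $Z_1$.

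Lemma \ref{lem:eke} provides a function $0<Z\le\Theta$ that satisfies \eqref{eq:mom}, with $\cE(Z)\le C\fe$ and $\E|Z^2-Z_1^2|\le C\theta_0$. Where $Z<\Theta/8$, we have $Z^2\le|Z^2-Z_1^2|$. By Lemma \ref{lem:energy} iii), the function $Y(x,\om)=\E_yZ(x,y,\om)$ has $\cE(Y)\le C\fe$.

Put $Z_*(\om)^2=\E_{x,y}Z(x,y,\om)^2$, and suppress $\om$ from the notation. We take $\theta_0$ small and use Markov's inequality and \eqref{eq:slice}. Outside a set of $\om$ of $Z_1^2$-mass at most $\delta/2$, we obtain
\begin{gather}
\E_{x,y,z}\frac{Z(x,z)^{2+3s}}{Z(y,z)^{3s}}+\E_{x,z}\frac{Z(x,z)^{2+3s}}{Z(z,z)^{3s}}\le CZ_*^2,\label{eq:g1}\\
\E_y\,d_{\Theta(\cdot,y)}\Big(\frac{Z(\cdot,y)}{\Theta(\cdot,y)}\Big)+d_\Psi(Y/\Psi)\le\frac{C\fe}\rho Z_*^2,\label{eq:g2}\\
\E_{x,y}\,Z^2\,\one\{Z\ge\Theta/8\}\ge Z_*^2/2 .\label{eq:g3}
\end{gather}
We show that every such $\om$ is regular. Dividing $Z$, $Y$ and $\Theta$ by $Z_*$, we may assume $Z_*=1$. We take $A=\Theta$.

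{\it Step 2: moments of $Z$.} Let $q(z)=\|Z(\cdot,z)\|_2$ and $r(z)=\|Z(\cdot,z)\|_{2+3s}$, so that $q\le r$ and $\E q^2=1$. Since $\E_yZ(y,z)^{-3s}\ge r(z)^{-3s}$, the bound \eqref{eq:g1} gives $\|r\|_2\le C$. By the symmetry of $Z$ and Minkowski's inequality, $\|q\|_{2+3s}\le\|r\|_2\le C$.

Jensen's inequality for the probability density $q^2$ gives
\[
q(y)^{-3s}=\Big(\E_z\,q(z)^2\,\frac{Z(y,z)^2}{q(z)^2}\Big)^{-3s/2}\le\E_z\,q(z)^{2+3s}Z(y,z)^{-3s},
\]
and so $\|1/q\|_{3s}\le C$. Write $Z^{-s}=(q^{2+3s}Z^{-3s})^{1/3}q^{-(2+3s)/3}$ and apply H\"older's inequality with \eqref{eq:g1}. Using also $Y\le q$ and Jensen's inequality, we find
\begin{equation}\label{eq:Zmom}
\|1/Z(x,y)\|_s+\|1/Z(x,x)\|_s+\|1/Y\|_s+\|Y\|_s\le C .
\end{equation}

{\it Step 3: comparison with the ground states.} Consider the set of $z$ for which $Z(x,z)\ge\Theta(x,z)/8$ for some $x$. By \eqref{eq:g3} it carries at least half of $\E q^2$. As $\|q\|_4\le C$, it contains at least $cV$ points. By Markov's inequality, it contains a point $z$ such that $h=Z(\cdot,z)$ and $g=h/\Theta(\cdot,z)$ satisfy
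\[
\|h\|_s+\|1/h\|_s+1/Z(z,z)\le C,\qquad d_{\Theta(\cdot,z)}(g)\le C\fe/\rho .
\]
Now $d_h(\log g)\le d_{\Theta(\cdot,z)}(g)$, because $\log^2(g/g')\le(g-g')^2/(gg')$. Also $\min h\ge cV^{-1/s}$. By \eqref{eq:res}, the squared oscillation of $\log g$ is at most
\[
CV^{2/s}\fe/\rho\le CL^{\eps/2}\,\xi/L\le C,
\]
where we used \eqref{eq:hyp}. Hence $\Theta(\cdot,z)\le Ch$. Inequality \eqref{eq:star} with $b=\Theta(\cdot,z)$ extends this bound from one column to the whole matrix:
\begin{equation}\label{eq:Theta}
Z(x,y)\le\Theta(x,y)\le\frac{2\Theta(x,z)\Theta(y,z)}{\Theta(z,z)}\le Ch(x)h(y).
\end{equation}
The same argument bounds the oscillation of $\log(Y/\Psi)$. We choose the multiple $\psi$ of $\Psi$ with $\E(Y/\psi)=1$. Then $cY\le\psi\le CY$, and \eqref{eq:R1} follows from \eqref{eq:Zmom}.

{\it Step 4: the vector $w$.} Let $w(y)=V^{-1}\E_x[Z(x,y)/\Theta(x,y)]$. Then
\[
(Y-Aw)(x)=\E_y\,\Theta(x,y)\Big(\frac{Z(x,y)}{\Theta(x,y)}-Vw(y)\Big).
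\]
By \eqref{eq:poinc}, \eqref{eq:Theta}, \eqref{eq:g2} and \eqref{eq:Zmom},
\[
\|Y-Aw\|_*\le CL\,\E_y\,h(y)\,\|1/Z(\cdot,y)\|_6\;d_{\Theta(\cdot,y)}\Big(\frac{Z(\cdot,y)}{\Theta(\cdot,y)}\Big)^{1/2}\le CL(\fe/\rho)^{1/2}.
\]
Inequality \eqref{eq:poinc} gives the same bound for $Y-\psi=\psi(Y/\psi-1)$. Finally,
\[
w\cdot\psi=\E_{x,y}\frac{\psi(y)Z(x,y)}{\Theta(x,y)}\ge c\Big(\E_{x,y}\frac{h(x)h(y)}{Y(y)Z(x,y)}\Big)^{-1}\ge c .
\]
This proves \eqref{eq:R2}.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\subsection{Lower bound}

Let $\Phi$ be a real eigenfunction with $K\Phi=\gamma_N\Phi$, and put $f=\Phi/\Psi$. We assume that
\[
\gamma_N\le\fe:=\frac{\theta}{\xi L}
\]
and derive a contradiction for a small constant $\theta>0$. The constants below do not depend on $\theta$. Once $\theta$ is fixed, we enlarge $C$ in \eqref{eq:hyp} so that $U/V\le\fe$.

{\it Step 1: a subsolution.} Let $P=B(\Psi)>0$ and $\lambda=B(\Phi,\Psi)/(2P)$. Both are functions of $\om$. For $r\in\mathbb R$ we set
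\begin{equation}\label{eq:Fr}
F_r=-B(\Phi-r\Psi)-r^2P=F-2P(r-\lambda)^2,\qquad F=2\lambda^2P-B(\Phi).
\end{equation}
We further define
\[
S=\max(F,0),\qquad v=S/P,\qquad t=v+\lambda^2 .
\]
By Proposition \ref{prop:bochner}, $S\neq0$.

For $r=f(x,\om)$, inequality \eqref{eq:star} with $y=x$ gives $B(\Phi-r\Psi)(\om)\le0$. Hence $2(r-\lambda)^2\le v+r^2$, which implies
\begin{equation}\label{eq:fbound}
|f(x,\om)|\le5\,t(\om)^{1/2}\qquad\text{for all }x,\om .
\end{equation}

Fix $\om$ with $S(\om)>0$ and take $r=\lambda(\om)$. Let $D_1(\om)=D(\Phi-r\Psi)(\om)$. At $\om$ we have $B(\Phi-r\Psi,\Phi)=-S$, so \eqref{eq:bochner} gives $(K+\alpha)F_r\le2\gamma_NS-D_1$ there. The function $S-F_r$ vanishes at $\om$ and is at least $2P'(\lambda-\lambda')^2$ at a neighbor. Therefore, on $\{S>0\}$,
\[
(K+\alpha)S+D_1+2\sum_{\om'\sim\om}P'(\lambda-\lambda')^2\le2\fe S .
\]
We multiply by $S$ and average. This gives $\cE(S)\le2\fe\|S\|^2$. Using \eqref{eq:gsr} with $Y=P$, and $(K+\alpha)P\ge D(\Psi)$, we also get
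\begin{equation}\label{eq:Sen}
\tfrac12\E\sum_{\om'\sim\om}PP'Q+\E\,S^2\Big(\frac{D_1}S+\frac{D(\Psi)}P\Big)\le2\fe\|S\|^2,
\end{equation}
where $Q=(v-v')^2+2(v+v')(\lambda-\lambda')^2$.

{\it Step 2: localization.} If $v>0$, then
\begin{equation}\label{eq:elem}
vv'\frac{(t-t')^2}{(t+t')^2}\le2Q,\qquad\text{and}\qquad v^2\,\frac{t'}t\le CQ\quad\text{when }t'\ge4t .
\end{equation}
The first bound follows from $(\lambda+\lambda')^2\le2(t+t')$ and $4vv'\le(v+v')(t+t')$. For the second, either $v'\ge t'/2$, and then $v'-v\ge t'/4$; or $\lambda'^2\ge t'/2\ge2\lambda^2$, and then $(\lambda-\lambda')^2\ge ct'$.

On $\{S>0\}$ we define
\[
W=\frac{D_1}S+\frac{D(\Psi)}P+\sum_{\om'\sim\om:\ t'\ge4t}\frac{P't'}{Pt}.
\]
By \eqref{eq:gsr}, \eqref{eq:part}, \eqref{eq:Sen} and \eqref{eq:elem}, the functions $X_j=\chi_j(t)S$ satisfy
\[
\sum_j\big[\cE(X_j)+\E\,WX_j^2\big]\le C\fe\sum_j\|X_j\|^2 .
\]
Normalizing a suitable $X_j$, we obtain a number $\tau>0$ and a symmetric $X\ge0$, supported in $\{S>0\}$, with
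\begin{equation}\label{eq:X}
\|X\|=1,\qquad\cE(X)+\E\,WX^2\le C\fe,\qquad\tau^2\le t\le4\tau^2\ \text{ on }\operatorname{supp}X .
\end{equation}

Let $Y=N^{-1/2}a_0^*X$ and $Z=(N+1)^{-1/2}a_0^*Y$. Thus $Y(x,\om)$ is the average of $X(\om)$ over all permutations of $(x,\om)$, and $Z(x,y,\om)$ is its average over all permutations of $(x,y,\om)$. Lemma \ref{lem:energy} iii) and \eqref{eq:bec} give
\begin{equation}\label{eq:YZ}
\cE(Y)+\cE(Z)\le C\fe,\qquad c\le\|Z\|\le\|Y\|\le1 .
\end{equation}
By \eqref{eq:fbound} and the symmetry of $f$, we have $|f|\le10\tau$ on $\operatorname{supp}Y$.

{\it Step 3: a Caccioppoli inequality.} We claim that
\begin{equation}\label{eq:cacc}
\cE(fY)\le C\fe\tau^2 .
\end{equation}
By \eqref{eq:gsr}, $\cE(fY)=\gamma_N\|fY\|^2+\cD_\Phi(Y/\Psi)$. The edges with $|f|\le40\tau$ at both ends contribute at most $C\tau^2\cE(Y)$ to the last term. Any other edge with a non-zero contribution joins a point $\eta\in\operatorname{supp}Y$ to a point with $|f'|>40\tau$, where $Y$ vanishes. Since $Y^2$ is bounded by the symmetrization of $X^2$, these edges contribute at most
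\begin{equation}\label{eq:tail}
10\tau\,\E_\eta\,Y^2\sum_{\eta'\sim\eta:\,|f'|>40\tau}\frac{|\Phi'|}{\Psi}
\le10\tau\,\E_{x,\om}\,X(\om)^2\sum_{\om'\sim\om:\,|f(x,\om')|>40\tau}\frac{|\Phi(x,\om')|}{\Psi(x,\om)} .
\end{equation}
Jumps of the particle at $x$ do not appear on the right, because of \eqref{eq:fbound}.

Consider a term of the last sum with $X(\om)>0$, in which a particle moves from $z$ to $z'$. By \eqref{eq:fbound}, $t'\ge64\tau^2\ge4t$. Let $r=\pm20\tau$ have the sign of $f(x,\om')$, and let $b=(\Phi-r\Psi)(\cdot,\om')$. Since $|f(z,\om')|=|f(z',\om)|\le10\tau$, the entries $b(x)$ and $b(z)$ have opposite signs, and
\[
|b(x)|\ge\tfrac12|\Phi(x,\om')|,\qquad|b(z)|\ge10\tau\,\Psi(z',\om).
\]
We apply \eqref{eq:star} first to $b$ at $\om'$, using \eqref{eq:Fr}, and then to $\Psi(\cdot,\om)$ at $\om$. As $\Theta(x,z,\om')=\Theta(x,z',\om)$, this yields
\[
10\tau\,\Psi(z',\om)|\Phi(x,\om')|\le\Theta(x,z',\om)\,P'(v'+r^2)\le\frac{2\Psi(x,\om)\Psi(z',\om)}{P}\,P'(v'+r^2).
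\]
Thus $\tau|\Phi(x,\om')|/\Psi(x,\om)\le C\tau^2P't'/(Pt)$, and \eqref{eq:tail} is at most $C\tau^2\,\E\,WX^2$. This proves \eqref{eq:cacc}.

{\it Step 4: choice of a configuration.} We claim that there are a constant $M$ and a configuration $\om$ with $X(\om)>0$ such that
\begin{enumerate}[a)]
\item $W(\om)\le M\fe$;
\item $d_\Psi(fY/\Psi)+\tau^2d_\Psi(Y/\Psi)\le M\tau^2X(\om)^2\fe/\rho$, where all functions are taken at $(\cdot,\om)$;
\item $\om$ is $(M,\fe)$-regular;
\item $\E_xY(x,\om)>X(\om)/M^4$.
\end{enumerate}
For a set $I$ of points $(x,y,\om)$, let $m(I)=\E\,\one_IXZ$. The total mass of $m$ is $\|Z\|^2\ge c$, and $m(I)\le\min(\|\one_IX\|,\|\one_IZ\|)$.

By \eqref{eq:X}, \eqref{eq:YZ}, \eqref{eq:cacc} and \eqref{eq:slice}, the set where a) or b) fails has $m$-mass at most $CM^{-1/2}$. By Proposition \ref{prop:reg}, applied to $Z$ with $C\fe$ in place of $\fe$, the set where c) fails has arbitrarily small mass if $M$ is large and $\theta$ is small.

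As for d), the set $\{Y\le Z/M\}$ is invariant under permutations of $(x,\om)$. Its mass therefore equals $\E\,\one\{Y\le Z/M\}YZ\le1/M$. The set $\{Z\le X/M\}$ also has mass at most $1/M$. Outside these two sets, $Y\ge X/M^2$. If d) fails and $X(\om)>0$, the last inequality holds for at most a fraction $M^{-2}$ of the sites $x$. So d) fails on a set of mass at most $3/M$. This proves the claim.

{\it Step 5: conclusion.} We fix this $\om$ and absorb $M$ into the constants. We replace $A_\om$ and $\Psi(\cdot,\om)$ by their multiples $A$ and $\psi$ from c), and $\Phi(\cdot,\om)$ by $f\psi$. This multiplies the numbers $P,S,D_1,D(\Psi)$ by a common factor and does not affect $f,v,\lambda,t$ or b). Put $u_0=A^{-1}\psi$ and $u_1=A^{-1}((f-\lambda)\psi)$. By a) and Cauchy--Schwarz, for every $b\in\mathbb R^\Lambda$,
\begin{equation}\label{eq:dual}
|u_0\cdot b|\le C(\fe P/U)^{1/2}\|b\|_*,\qquad|u_1\cdot b|\le C\tau(\fe P/U)^{1/2}\|b\|_* .
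\end{equation}
Note that $(\fe/U)(L^2\fe/\rho)=\theta^2$. From \eqref{eq:R2},
\[
P=w\cdot\psi+u_0\cdot(\psi-Aw)\ge c-C\theta P^{1/2},
\]
and hence $P\ge c$.

Let $\zeta=Y(\cdot,\om)/\psi$. By b) and \eqref{eq:sob}, $\|\zeta-\E\zeta\|_3\le C(\fe/(\rho L))^{1/2}X(\om)\le C\theta^{1/2}X(\om)$. With d), this gives $\E\zeta\ge cX(\om)$ for small $\theta$. Set $\bar f=\E(f\zeta)/\E\zeta$ and $b=(f-\bar f)\psi$. We have
\[
(f-\bar f)\,\E\zeta=\big(f\zeta-\E(f\zeta)\big)-f(\zeta-\E\zeta).
\]
Since $|f(\cdot,\om)|\le10\tau$, the bounds b) and \eqref{eq:poinc} give $\|b\|_*^2\le C\tau^2L^2\fe/\rho$.

The definitions of $\lambda$ and $S$ show that
\[
u_0\cdot b=(2\lambda-\bar f)P,\qquad u_1\cdot b=-(v+\lambda\bar f)P .
\]
By \eqref{eq:dual} and $P\ge c$, we get $|2\lambda-\bar f|\le C\theta\tau$ and $|v+\lambda\bar f|\le C\theta\tau^2$. As $|\lambda|\le2\tau$, we arrive at
\[
\tau^2\le t\le v+2\lambda^2\le C\theta\tau^2 .
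\]
This is impossible for small $\theta$, and the lower bound in \eqref{eq:main} is proved.

\subsection{Upper bound}\label{sec:upper}

We use a classical double commutator argument, as in \cite{W}. Let $\|\Psi\|=1$, $p\ne0$ and $e_p(x)=e^{ip\cdot x}$. Put
\[
T_1=\sum_je_p(x_j),\qquad T_2=\sum_j|e_0\rangle\langle e_p|_j .
\]
With $g(w)=\E\,\Psi(x,\om)\Psi(x+w,\om)\ge0$, we have
\[
\langle\Psi,[T_2,T_1]\Psi\rangle=N\,\E_w(1-\cos p\cdot w)\,g(w).
\]
By \eqref{eq:mom} and \eqref{eq:holder}, $g(w)\ge c$ for at least three quarters of all $w$. The function $1-\cos p\cdot w$ has mean one and takes values in $[0,2]$. So the expectation above is at least $cN$.

The vectors $T_i\Psi$ and $T_i^*\Psi$ have momentum $\pm p$, and $\gamma_N(p)=\gamma_N(-p)$. By Cauchy--Schwarz,
\[
cN\gamma_N(p)\le(I_1I_2)^{1/2},\qquad I_i=\cE(T_i\Psi)+\cE(T_i^*\Psi)=\langle\Psi,[T_i^*,[H_N,T_i]]\Psi\rangle .
\]
From \eqref{eq:gsr}, $I_1\le2N\hat p^2$. The kinetic energy contributes at most $N\hat p^2$ to $I_2$. By \eqref{eq:dc} below, the interaction contributes at most $C(UN^2/V+E_N)\le CN\mu$. Hence $\gamma_N(p)\le C\epsilon(p)$. The choice $|p|=2\pi/L$ gives the upper bound in \eqref{eq:main}. \qed

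\appendix

\section{Proof of Lemma \ref{lem:energy}}\label{sec:app}

\subsection{Chemical potential}

We use Neumann localization, following \cite{LY}. Let $I$ be a box with side lengths in $[b,2b]$, and let $e_I(j)$ be the Neumann ground state energy of $j$ particles in $I$. Effective resistances in such three-dimensional boxes are bounded, that is, $|F(x)-F(y)|^2\le C\sum_I|\nabla F|^2$. Applying this to the first variable of a two-particle function, with $y$ the position of the second particle, we get $e_I(2)\ge cUb^{-3}$. By superadditivity, $e_I(j)\ge cUb^{-3}(j-1)$.

This improves to $e_I(j)\ge cUb^{-3}j(j-1)$. For $j<16$ there is nothing to prove, and for $j\ge2|I|$ the interaction alone suffices. In the remaining range, we divide $I$ into boxes with sides in $[b',2b']$, where $b'=\lceil(2|I|/j)^{1/3}\rceil$. There are at most $j/2$ of them, and we use the linear bound in each.

Consequently, for any number of particles and any partition of $\Lambda$ into boxes with sides in $[b,2b]$,
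\begin{equation}\label{eq:box}
H\ge cUb^{-3}\sum_I\cN_I(\cN_I-1),
\end{equation}
where $\cN_I$ counts the particles in $I$. With $b=L$ and convexity, $E_{n+1}-E_n\ge E_n/n\ge c\mu$. The trial function $1\otimes\Psi_j$ gives $E_{j+1}-E_j\le Uj/V\le2\mu$ for all $j\le2N$. This proves i).

\subsection{Local density}

Write $\cN(g)=\sum_ig(x_i)$. For $0\le\ph\le1$, let
\[
H[\ph]=\sum_i\big(\ph(-\Delta)\ph\big)_i+U\sum_{i<j}\ph(x_i)^4\one_{x_i=x_j}.
\]
For $J\subset\{1,\dots,n\}$ put $X_J=X\prod_{i\in J}\ph(x_i)\prod_{i\notin J}(1-\ph(x_i)^2)^{1/2}$. Then $\langle X,H[\ph]X\rangle=\sum_J\langle X_J,H^JX_J\rangle$, where $H^J$ is the Hamiltonian of the particles in $J$. Since $H^J\ge E_n-2\mu(n-|J|)$,
\begin{equation}\label{eq:thin}
H[\ph]\ge E_n-2\mu\,\cN(1-\ph^2).
\end{equation}
Fix a normalized $X$ and write $\langle\cdot\rangle$ for expectations in $X$. Set
\[
\rho_1=\max_z\,\xi^{-3}\langle\cN(e^{-|\cdot-z|/\xi})\rangle,\qquad\rho_2=\max_z\,\langle\cN_z\rangle .
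\]

First choose $z$ attaining $\rho_1$, and let $\ph^2=\frac12e^{-|\cdot-z|/\xi}$. The IMS formula gives
\[
H_n\ge H[\ph]+H[(1-\ph^2)^{1/2}]-C\mu\,\cN(\ph^2).
\]
By \eqref{eq:thin}, $K\ge H[\ph]-C\mu\cN(\ph^2)$. We apply \eqref{eq:box} to each $H^J$, with $b=\lceil\xi\rceil$, and use Jensen's inequality. With $s_I=\langle\cN(\ph^2\one_I)\rangle$, we find
\[
\cE(X)\ge cU\xi^{-3}\sum_Is_I^2-C\mu\sum_Is_I .
\]
Here $\sum_Is_I=\xi^3\rho_1/2$ and $s_I\le Ce^{-\operatorname{dist}(I,z)/\xi}\xi^3\rho_1$. A bounded number of boxes thus carries half of the sum, and $\sum_Is_I^2\ge c\xi^6\rho_1^2$. It follows that $\rho_1\le C(\rho+\cE(X))$.

Next choose $z$ attaining $\rho_2$. Let $g=\int_0^{\xi^2}\pi_t(\cdot-z)\,dt$ and $\ph=1/(1+g)$. Then $0\le g\le C$ and $-\Delta g=\one_{\{z\}}-\pi_{\xi^2}(\cdot-z)$. The one-particle case of \eqref{eq:gsr}, with $Y=1+g\ge1$, gives
\[
-\Delta\ge\ph(-\Delta)\ph+\frac{-\Delta g}{1+g}.
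\]
With \eqref{eq:thin}, we obtain
\[
K\ge c\,\cN_z-\cN(\pi_{\xi^2}(\cdot-z))-4\mu\,\cN(g).
\]
The times $t\le\delta\xi^2$ contribute at most $\delta\rho_2$ to $\mu\langle\cN(g)\rangle$. By \eqref{eq:heat}, the other negative terms are bounded by $C_\delta\rho_1$. Taking $\delta$ small gives $\rho_2\le C(\cE(X)+\rho_1)$, which proves ii).

\subsection{Adding and removing a particle}

Let $\Pi=\one_{x_1=x_2}$. If $\|R\|\le r$ and $\|\Pi R\|,\|\Pi R^*\|\le rV^{-1/2}$, then expanding the commutators gives
\begin{equation}\label{eq:dc}
|\langle X,[R^*,[\Pi,R]]X\rangle|\le4r^2\langle X,(V^{-1}+\Pi)X\rangle .
\end{equation}
In Section \ref{sec:upper} this is used with $R=|e_0\rangle\langle e_p|_1+|e_0\rangle\langle e_p|_2$ and $r=2$.

Let $\|X\|=1$ and $\nu=E_{n+1}-E_n$. Consider the operator $\widetilde K$ on Fock space that equals $H_j-E_n-\nu(j-n)$ on $j$ particles. By convexity, $\widetilde K\ge K$ in every sector. On $n$ particles, $[a_0,[\widetilde K,a_0^*]]=2Un/V-\nu$. Hence
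\begin{equation}\label{eq:add}
\cE(a_0^*X)+\cE(a_0X)\le2Un/V+\cE(X)+2\langle a_0^*a_0X,KX\rangle .
\end{equation}
We bound the last term by localizing in the number of condensed particles, as in \cite{LNSS}. Let $F=(2-a_0^*a_0/n)^{1/2}$. From $F^2K+KF^2=2FKF+[F,[F,K]]$ we get
\[
2\langle a_0^*a_0X,KX\rangle\le4n\,\cE(X)+n\,|\langle X,[F,[F,H_n]]X\rangle| .
\]
The operator $F$ commutes with the kinetic energy. Let $F_0$ be defined like $F$, but without counting the first two particles. Then $F_0$ commutes with $F$ and with $\Pi$. The difference $R=F-F_0$ has norm at most $1/n$, and it vanishes when the first two particles are both orthogonal to $e_0$. So \eqref{eq:dc} applies with $r=2/n$. Summing over pairs,
\[
|\langle X,[F,[F,H_n]]X\rangle|\le C\big(U/V+n^{-2}\langle X,H_nX\rangle\big)\le C\big(U/V+\cE(X)\big).
\]
Together with \eqref{eq:add}, this proves iii). \qed

\end{document}
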